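\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\on}{\operatorname}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\SU}{\on{SU}}
\newcommand{\tr}{\on{tr}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\rk}{\on{rk}}
\newcommand{\Sig}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\f}{\frac}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

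\begin{document}
\sloppy

\title[Concentration of Liouville measures]
{Concentration of Liouville measures on\\
moduli spaces of flat bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gaussian concentration, at the optimal rate in $n$, for the
Liouville measure on the moduli space of flat $\SU(n)$-bundles over a
closed surface of genus at least two. In particular these spaces form a
L\'evy family, which answers a question of Magee.
\end{abstract}
\maketitle

\section{Introduction}

Haar measure on a large unitary group is concentrated. By a theorem of
Gromov and Milman \cite{GM}, a function on $\SU(n)^r$ that is
1-Lipschitz for the Hilbert-Schmidt distance differs from its mean by
more than $t$ with probability at most $2e^{-cnt^2}$. This is a
statement about representations of a free group, that is, about flat
bundles over a surface with boundary. It has been a basic tool in random
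matrix theory since Voiculescu's work on asymptotic freeness \cite{Vo}.

For the fundamental group $\Gamma$ of a closed surface of genus
$h\ge 2$, the place of Haar measure is taken by the Liouville measure
$\mu$ of the Atiyah-Bott-Goldman symplectic form \cite{AB,Go1}. Magee
\cite{Ma1,Ma2} proved that the expected trace of a non-trivial element
of $\Gamma$ stays bounded as $n\to\infty$. He asked
\cite[Section 1.2]{Ma2} whether the moduli spaces have the concentration
property of a L\'evy family, and pointed to their non-compactness as an
obstacle. Dahlqvist \cite{Da} has since shown that normalized traces
converge in probability. To our knowledge, no concentration inequality
for general Lipschitz functions was known.

In this paper we answer Magee's question. We show that
$$ \mu\Big(\big|f-\int f\,d\mu\big|\ge t\Big)\le Ce^{-cnt^2} $$
for every 1-Lipschitz function $f$ on $\on{Hom}(\Gamma,\SU(n))$ and all
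$t\ge0$, with constants depending only on the genus. The factor $n$ in
the exponent is optimal. We also prove exponential concentration, on the
same scale $n^{-1/2}$, for the Riemannian distance on the moduli space.

Our starting point is the theory of Alekseev, Meinrenken and Woodward
\cite{AMW}. They identify $\mu$ with the reduction of Haar measure on
$\SU(n)^{2h}$, and show that Duistermaat-Heckman (DH) measures are
convolved when surfaces are glued. It follows that on each half of the
surface $\mu$ is close to Haar measure. Using Hamiltonian flows, which
preserve $\mu$, we pass from loops in one half to arbitrary loops. The
Fourier series of the DH-measure gives bounds for long loops.

These estimates are then used to compare $\mu$ with a measure of
positive curvature. By the theorem of Quillen and Takhtajan-Zograf, the
Ricci form of $(\det\Delta)\mu$, where $\Delta$ is the Laplacian of the
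adjoint bundle, is $\f{n}{2\pi}$ times the K\"ahler form. We show that
removing the determinant costs at most $\f n7$ of this curvature, if one
changes the measure by an exponentially small amount. The theorem
follows from H\"ormander's $L^2$-estimate and Kiselman's minimum
principle.

\vskip.2in
\begin{center}{\bf Notation.}\end{center}
\vskip.1in

We write $G=\SU(n)$ and fix a closed oriented surface $\Sig$ of genus
$h\ge2$, with fundamental group $\Gamma$ and standard generators
$a_1,b_1,\ldots,a_h,b_h$. The word length of $\gamma\in\Gamma$ is
$|\gamma|$. For a matrix or operator $x$, the Hilbert-Schmidt, trace and
operator norms are $|x|$, $|x|_1$ and $|x|_\infty$. The first of these
defines the inner product on $\mathfrak{su}(n)$. Haar measures have
mass one. The letters $c,C$ denote positive constants which may change
from line to line, but never depend on $n$. In all proofs $n$ is assumed
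to be large.

\section{Moduli spaces of flat bundles}
This Section collects the known facts on which the proof rests.

\subsection{The Liouville measure}
Let $\Phi:G^{2h}\to G$ be the product of commutators, and
$R=\Phi^{-1}(e)=\on{Hom}(\Gamma,G)$. The conjugacy classes of irreducible
representations form a symplectic manifold $\M\subset R/G$ of finite
volume. We denote by $\mu$ its normalized Liouville measure, and also
the $G$-invariant lift to $R$. For $\gamma\in\Gamma$ put
$\tr_\gamma(\rho)=\tr\rho(\gamma)$ and $\tau_\gamma=\tr_\gamma/n$.

Let $\chi_\lam$ be the irreducible characters of $G$, $d_\lam$ their
degrees, and $\zeta(s)=\sum_\lam d_\lam^{-s}$. For each $s>0$,
\begin{equation}\label{eq:zeta}
\zeta(s)\to1\qquad (n\to\infty)
\end{equation}
by \cite{GLM}. According to \cite{AMW}, the Liouville measure of the
fusion product $G^{2j}$ is Haar measure, and its DH-measure has density
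$$\m_j=\sum_\lam d_\lam^{1-2j}\chi_\lam .$$
The volume of $\M$ is proportional to $\m_h(e)=\zeta(2h-2)$, which is
Witten's formula. We need its version with a continuous test function
$f$ on $G^{2h}$, due to Sengupta \cite{Se} (see also \cite{Ma1}):
\begin{equation}\label{eq:fourier}
\zeta(2h-2)\int_R f\,d\mu=\lim_{t\to0^+}\sum_\lam e^{-tp(\lam)}d_\lam
\int_{G^{2h}}f\ \Phi^*\chi_\lam .
\end{equation}
Here $p(\lam)$ is the Casimir eigenvalue.

\subsection{Hamiltonian flows}
An invariant smooth real function on $G^{2h}$ has a Hamiltonian flow,
which is equivariant and preserves $\Phi$ \cite{AMM}. Its flow on $\M$
is therefore complete, and preserves $\mu$. Goldman's formula \cite{Go2}
states that, up to a universal non-zero factor,
\begin{equation}\label{eq:goldman}
n\{\tau_\alpha,\tau_\beta\}=\sum_{p\in\alpha\cap\beta}\eps_p\,
(\tau_{\alpha_p\beta_p}-\tau_\alpha\tau_\beta).
\end{equation}
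The loops $\alpha,\beta$ are taken transverse, $\eps_p$ is the sign of
the intersection, and $\alpha_p\beta_p$ is their product at $p$.

\subsection{The K\"ahler structure}
Choose a hyperbolic metric on $\Sig=\Gamma\backslash\HH$. The space of
$G$-connections $A$ on the trivial bundle is a complex vector space,
via $A\mapsto A^{0,1}$, with Hermitian norm the $L^2$-norm $\|A\|$. The
complex gauge group $C^\infty(\Sig,\on{SL}(n,\C))$ acts on it. By
Narasimhan-Seshadri \cite{NS}, the connections defining stable bundles
admit a holomorphic map $\pi$ onto $\M$. It has local holomorphic
sections, and its fibers are the complex gauge orbits. The manifold
$\M$ is Zariski open in a normal projective variety, with complement of
codimension at least two for $n\ge3$. Hence all holomorphic functions on
$\M$ are constant.

The tangent space to $\M$ at a flat connection $B$ is the space of
$B$-harmonic 1-forms. Let $\om$ be the K\"ahler form obtained by
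restricting $\ddb\|A\|^2$ to this space. It is a constant multiple of
the symplectic form.

Donaldson's functional \cite{Do}, taken relative to the flat metric, is
a gauge invariant function $\D\ge0$ on stable connections. It vanishes
on flat connections, and on every holomorphic family it is smooth and
satisfies
\begin{equation}\label{eq:donaldson}
\ddb\D=\ddb\|A\|^2-\pi^*\om .
\end{equation}
(This is the Bott-Chern formula for the second Chern character,
integrated over $\Sig$.)

If a measure is locally $e^{-\phi}$ times Lebesgue measure in
holomorphic coordinates, its Ricci form is $\ddb\phi$. Let $\Delta$ be
the Laplacian on sections of the flat bundle with fiber
$\mathfrak{su}(n)$, and $\det\Delta$ its zeta-regularized determinant.
The curvature formula of Quillen \cite{Qu} and Takhtajan-Zograf
\cite{TZ} reads
\begin{equation}\label{eq:quillen}
\on{Ric}\big((\det\Delta)\,\mu\big)=\f{n}{2\pi}\,\om .
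\end{equation}
The value of the constant will matter. For $A^{0,1}=u\,d\bar z$,
Quillen's potential is
$\f1\pi\int|\on{ad}u|^2dx\,dy=\f{2n}{\pi}\int|u|^2dx\,dy
=\f{n}{2\pi}\|A\|^2$.

\subsection{Distances}\label{sec:dist}
We give $G^{2h}$ the distance $d(x,y)=(\sum_j|x_j-y_j|^2)^{1/2}$, and
write $d$ also for the induced distances on $R$ and $\M$. Let $d_\M$ be
the Riemannian distance of the $L^2$-metric on $\M$.

Take smooth based loops representing the generators, and move them by
the time-one flows of small linear combinations of vector fields
spanning $T\Sig$. This gives a compact family of loop systems
$\mathbf c$, with a probability measure for which the average of arc
length is bounded by a multiple of area. Thus for every 1-form $\alpha$,
\begin{equation}\label{eq:average}
\on{avg}_{\mathbf c}\Big(\int_{\mathbf c}|\alpha|\Big)^2\le C\|\alpha\|^2 .
\end{equation}
The holonomies of $A$ and $B$ along $\mathbf c$ are at distance at most
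$\int_{\mathbf c}|A-B|$. For flat connections we obtain
\begin{equation}\label{eq:dist}
d(\pi(A),\pi(B))\le C\|A-B\|,\qquad\mbox{and hence}\qquad d\le C\,d_\M .
\end{equation}

\section{Concentration inequalities}
We can now state the main result.

\begin{theorem}\label{th:main}
For each $h\ge2$ there are $c,C>0$ such that for all $n\ge2$, all
$t\ge0$, and every 1-Lipschitz function $f:(R,d)\to\R$,
$$ \mu\Big(\big|f-\int f\,d\mu\big|\ge t\Big)\le Ce^{-cnt^2}. $$
\end{theorem}

For the larger distance $d_\M$ we have the following version.

\begin{theorem}\label{th:riem}
For each hyperbolic metric on $\Sig$ there are $c,C>0$ such that for all
$n\ge2$, all $t\ge 0$, and every Borel set $E\subset\M$ with
$\mu(E)\ge\f12$,
$$ \mu\big(d_\M(\cdot,E)\ge t\big)\le C\exp\big(-c\min(\sqrt n\,t,\ n^2)\big).$$
\end{theorem}

Thus $(\M,\mu)$ is a L\'evy family for both distances. The two Theorems
are proved in Section \ref{sec:proofs}.

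\begin{example}
Let $x\in\C[\Gamma]$ be self-adjoint and $\phi:\R\to\R$ 1-Lipschitz. The
eigenvalue statistic $\tr\phi(\rho(x))$ is $C_x\sqrt n$-Lipschitz in
$\rho$. Its fluctuations therefore have Gaussian tail bounds that do
not depend on $n$.
\end{example}

\begin{remark}
The rate is optimal. Indeed Lemma \ref{lem:half} below shows that the
1-Lipschitz function $n^{-1/2}\on{Re}\tr_{a_1}$ has variance asymptotic
to $\f1{2n}$, as it does for Haar measure. We do not prove a lower bound
for the first eigenvalue of the Laplacian of $\M$. The Poincar\'e
inequality will be obtained only for a modification of $\mu$.
\end{remark}

\section{Traces}
In this Section we estimate the functions $\tr_\gamma$, first for loops
in one half of the surface and then in general.

\subsection{Fusion}
Write $\Gamma=\Gamma'*_{\la z\ra}\Gamma''$, where $z=[a_1,b_1]$,
$\Gamma'$ is free on $a_1,b_1$, and $\Gamma''$ is free on the remaining
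generators.

\begin{lemma}\label{lem:half}
The laws of $\rho|_{\Gamma'}$ and $\rho|_{\Gamma''}$ under $\mu$ have
densities with respect to Haar measure, whose $L^2$-distance from $1$
tends to zero. In particular, an event $E$ depending on only one of the
two restrictions satisfies $\mu(E)\le C\on{Haar}(E)^{1/2}$.
\end{lemma}

\begin{proof}
Since $\|\chi_\lam\|_{L^3}^3\le d_\lam$, we have
$\|\m_j-1\|_{L^3}\le\zeta(2/3)-1$ for all $j\ge1$. Suppose $f$ depends
on the first or the last $j$ handles. Integrating out the others in
\eqref{eq:fourier}, we see that the density is the pull-back of
$\m_{h-j}/\zeta(2h-2)$ under the moment map of $G^{2j}$. Now
$$\int_G(\m_{h-j}-1)^2\,\m_j\le\|\m_{h-j}-1\|_{L^3}^2\,\|\m_j\|_{L^3},$$
and \eqref{eq:zeta} applies.
\end{proof}

\subsection{Large deviations}
Call a sequence of functions $f_n$ {\em negligible} if for every
$\eps>0$ there are $c,C$ with $\mu(|f_n|>\eps)\le Ce^{-cn^2}$.

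\begin{proposition}\label{prop:ld}
For every $\gamma\ne1$, the function $\tau_\gamma$ is negligible.
\end{proposition}

\begin{proof}
If $\gamma$ is conjugate into $\Gamma'$ or $\Gamma''$, the statement for
Haar measure follows from asymptotic freeness \cite{Vo} and
concentration \cite{GM}. Lemma \ref{lem:half} transfers it to $\mu$.

Next, if $\tau_\alpha$ is negligible then so is
$n\{\tau_\alpha,\tau_\beta\}$, for any $\beta$. To see this let $H$ be
the real or imaginary part of $n\tau_\beta$, with flow $\phi_t$. By
\eqref{eq:goldman}, the bracket $\{\{\tau_\alpha,H\},H\}$ is bounded
independently of $n$. Hence
$$|\{\tau_\alpha,H\}|\le t^{-1}\big(|\tau_\alpha|+|\tau_\alpha\circ\phi_t|\big)+Ct$$
for all $t>0$. The claim follows because $\phi_t$ preserves $\mu$.

Any remaining $\gamma$ is conjugate to a product $x_1\cdots x_m$, with
$m$ even and the $x_i$ alternately in $\Gamma'\setminus\la z\ra$ and
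$\Gamma''\setminus\la z\ra$. We use induction on $m$. Let
$u_i=x_1\cdots x_i$ and $v_i=x_{i+1}\cdots x_m$. Apply
\eqref{eq:goldman} to $\alpha=z^{-k}$ and $\beta=x_1\cdots x_mz^k$, for
$k\ge1$. The signs of the $m$ crossings alternate, so the terms
$\tau_\alpha\tau_\beta$ cancel, and
\begin{equation}\label{eq:relation}
\tau_\gamma+\sum_{i=1}^{m-1}(-1)^i\,\tau_{z^ku_iz^{-k}v_i}
\end{equation}
is negligible. Average over $1\le k\le K$. For given $i$, let $u$ be the
one of $u_i,v_i$ with fewer factors, say $j\le m/2$ factors. By
Cauchy-Schwarz, the square of the modulus of the averaged $i$th term is
at most
$$ \f1K+\max_{0<|l|<K}|\tau_{uz^lu^{-1}z^{-l}}|. $$
Since $z$ is not a proper power, $\la z\ra$ is malnormal in $\Gamma'$
and in $\Gamma''$. If $j=1$, the commutator $uz^lu^{-1}z^{-l}$ is thus a
non-trivial element of one of these groups. If $j>1$ it is conjugate to
an alternating product with $2j-2<m$ factors. In both cases its
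normalized trace is negligible. So $|\tau_\gamma|$ is bounded by
$mK^{-1/2}$ plus a negligible function, and $K$ is arbitrary.
\end{proof}

\subsection{Second moments}
We also need a bound which is uniform in $\gamma$. The proof combines
Magee's truncation of the series \eqref{eq:fourier} in \cite{Ma1} with
the polynomial method of \cite{CGTV}, as Magee, Puder and van Handel
\cite{MPH} did for symmetric groups.

\begin{proposition}\label{prop:moment}
For all $\gamma\neq1$ and all $n$, we have
$\int|\tr_\gamma|^2d\mu\le C|\gamma|^{12}$.
\end{proposition}

\begin{proof}
Let $w$ be a word of length $L=|\gamma|$ representing $\gamma$, and
$f=n^{-2}|\tr w|^2$. We first show
\begin{equation}\label{eq:tail}
\Big|d_\lam\int_{G^{2h}}f\,\Phi^*\chi_\lam\Big|\le n^{CL}d_\lam^{-1}.
\end{equation}
The function $|\tr w|^2$ is a sum of $n^{2L}$ products
$\prod_jX_j(a_j)Y_j(b_j)$. Each factor is bounded by $1$, and is a matrix
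coefficient of a representation of dimension at most $n^{2L}$. Let
$\pi_\lam$ be the representation on $V_\lam$, and for one pair $X,Y$ put
$$ I=\int X(a)Y(b)\,\pi_\lam([a,b])\,da\,db .$$
The operator $\int X(a)\Ad\pi_\lam(a)\,da$ is a contraction of
$\on{End}(V_\lam)$. Its rank is at most $n^{4L}$, since the multiplicity
of an irreducible representation in $\on{End}(V_\lam)$ is bounded by its
dimension. Hence $I$ is a sum of at most $n^{4L}$ terms
$$ S\int Y(b)\tr(S'\pi_\lam(b))\,\pi_\lam(b)^{-1}db,\qquad |S|,|S'|\le1 .$$
By Schur orthogonality and Plancherel's formula, the last integral has
Hilbert-Schmidt norm at most $d_\lam^{-1}$. Thus
$|I|_1\le n^{4L}d_\lam^{-1}$. Multiplying over the $h\ge2$ handles gives
\eqref{eq:tail}.

In terms of fundamental weights write $\lam=\sum m_j\varpi_j$, and let
$|\lam|=\sum m_j\min(j,n-j)$. If $k$ is even, $n\ge4k^2$ and
$|\lam|>k$, then $d_\lam\ge n^{k/4}$. Indeed $d_\lam$ is monotone in
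each $m_j$. After dualizing and lowering the $m_j$ we may therefore
assume that $\lam=\varpi_j$ with $k/2\le j\le n/2$, or that $\lam$ is a
partition of some $l\in[k/2,k]$. In the first case
$d_\lam=\binom nj\ge\binom{n}{k/2}$, and in the second
$d_\lam\ge(n-l)^l/l!$.

Take $k$ to be a large fixed multiple of $L$. By \eqref{eq:tail}, the
terms of \eqref{eq:fourier} with $|\lam|>k$ contribute at most
$n^{CL-k/8}\zeta(1/2)\le n^{-2}$. The other weights correspond to pairs
of partitions $(\alpha,\beta)$ with $|\alpha|+|\beta|\le k$. By Koike
\cite{Ko} their characters are
$$ s_{\alpha,\beta}(x)=\sum_\eta(-1)^{|\eta|}s_{\alpha/\eta}(x)\,
s_{\beta/\eta'}(x^{-1}),$$
where a prime denotes the transposed partition. These are polynomials
in the $\tr x^{\pm j}$, with coefficients independent of $n$. Let
$\Xi(n)$ be their total contribution to \eqref{eq:fourier}.

The integrands are unchanged if a variable is multiplied by a scalar,
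so we may integrate over $\on{U}(n)^{2h}$. Each variable occurs at most
$l=CL$ times. By the Weingarten formula \cite{CS}, $\Xi(n)$ is rational
for $n>l$, with denominator dividing $n^2\prod_{|j|\le l}(n+j)^{2hl}$.
It is even in $n$. Indeed, the integral of a product of $r$ traces has
parity $(-1)^r$ \cite{MP}, and changing the signs of all $\tr x^{\pm j}$
takes $s_{\alpha,\beta}$ to $(-1)^{|\alpha|+|\beta|}s_{\alpha',\beta'}$.
The same sign appears in the degree $s_{\alpha,\beta}(e)$. Therefore
$$ P(n^{-2})=\Xi(n)\prod_{j=1}^l(1-j^2n^{-2})^{2hl}$$
is a Laurent polynomial in $n^{-2}$, of degree at most $q=CL^2$.
Proposition \ref{prop:ld} shows $\Xi(n)\to0$. So $P$ is a polynomial
with $P(0)=0$.

Let $n_1=CL^4\ge8q^2$, with $C$ large. Then $|P(n^{-2})|\le 2$ for all
$n\ge n_1$. These points leave gaps of length at most $2n_1^{-3}$ in
$J=[0,n_1^{-2}]$. Markov's inequality
$\sup_J|P'|\le2q^2n_1^2\sup_J|P|$ gives first $\sup_J|P|\le4$, and then
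$\sup_J|P'|\le CL^{12}$. Hence $|\Xi(n)|\le CL^{12}n^{-2}$ for
$n\ge n_1$. For $n<n_1$ use $|\tr_\gamma|\le n$.
\end{proof}

\section{The determinant of the Laplacian}\label{sec:det}
Our goal in this Section is to show that, away from a small set, the
logarithm of $\det\Delta$ is not too concave. We choose the hyperbolic
metric so that {\em all closed geodesics have length at least $3$}. The
Bolza surface has this property, and its unramified covers give examples
in every genus. Let $\F\subset\HH$ be a compact fundamental polygon.

\subsection{The trace formula}
Sums over $[\gamma]$ run over the non-trivial conjugacy classes of
$\Gamma$. Let $\ell=\ell_\gamma$ be the length of the closed geodesic,
and let $\gamma$ be the $k$th power of a primitive element,
$k=k_\gamma$. We pick representatives with $|\gamma|\le C\ell$.
Selberg's trace formula reads
$$\Tr e^{-t\Delta}=(n^2-1)v(t)+\sum_{[\gamma]}g_t(\gamma)(|\tr_\gamma|^2-1),
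\qquad
g_t(\gamma)=\f{\ell/k}{2\sinh(\ell/2)}\,\f{e^{-t/4-\ell^2/4t}}{\sqrt{4\pi t}},$$
where $v>0$, and $v(t)\le Ce^{-t/4}$ for $t\ge1$. It follows that
$\det\Delta$ is a constant multiple of the function $D$ on $\M$ given by
\begin{equation}\label{eq:D}
\log D=-\int_0^\infty\big(\Tr e^{-t\Delta}-(n^2-1)v(t)\big)\f{dt}t .
\end{equation}
Put $w_T(\gamma)=\int_0^Tg_t(\gamma)\,dt/t$. Then
\begin{equation}\label{eq:w}
k\ell\,w_\infty(\gamma)=\f{\ell}{e^\ell-1}<0.158 .
\end{equation}

Let $0<\nu_1\le\nu_2\le\cdots$ be the eigenvalues of $\Delta$. The
following consequence of Lemma \ref{lem:half} is proved in Appendix A.

\begin{proposition}\label{prop:small}
There is $\nu_*\in(0,\f18)$, independent of $n$, such that
$\nu_N>4\nu_*$ for $N\ge n^2$, and
$$\mu(\nu_N\le\nu)\le C\nu^{\,cn\sqrt N}\qquad(N\ge1,\ 0<\nu\le4\nu_*).$$
\end{proposition}

Let $T=(10/\nu_*)\log n$ and
$Q=\sum_{[\gamma]}w_T(\gamma)|\tr_\gamma|^2$.

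\begin{lemma}\label{lem:Q}
We have $\int Q\,d\mu\le n^{o(1)}$, and $\sqrt Q$ is
$n^{1/2+o(1)}$-Lipschitz for $d$. Furthermore $\log D\le n^{o(1)}$
everywhere, and $\log D\ge-Q-1$ where $\nu_1\ge\nu_*$.
\end{lemma}

\begin{proof}
There are $O(e^r)$ classes of length at most $r$, and
$g_t\le C\ell\,t^{-1/2}e^{-\ell-(\ell-t)^2/4t}$. So each sum
$\sum w_T(\gamma)\ell^j$ grows polynomially in $T$, and is $n^{o(1)}$.
The first two claims follow from Proposition \ref{prop:moment} and the
fact that $\tr_\gamma$ is $\sqrt n|\gamma|$-Lipschitz. For the others,
split \eqref{eq:D} at $T$. For $t\le T$ use
$-1\le|\tr_\gamma|^2-1\le|\tr_\gamma|^2$. For $t\ge T$ use the bound on
$v$, and $0\le\Tr e^{-t\Delta}\le Cn^2e^{-(t-1)\nu_1}$.
\end{proof}

\subsection{Removing the small eigenvalues}
Let $\varphi_0(u)=\sum_{j\ge0}u^{2^j}$, so that
$$\int_1^\infty e^{-t\nu}\f{dt}t=\int_1^2\varphi_0(e^{-s\nu})\f{ds}s .$$
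Choose a smooth function $\varphi$ on $[-1,1]$, equal to $\varphi_0$ on
$[-\f12,e^{-\nu_*}]$, with $0\le\varphi\le\varphi_0$ on $[0,1)$. Define
$$U=\int_1^2\Tr(\varphi_0-\varphi)(e^{-s\Delta})\f{ds}s\ge0,\qquad
F=\log D+U .$$
Then
\begin{equation}\label{eq:F}
F=\on{const}-\sum_{[\gamma]}w_1(\gamma)|\tr_\gamma|^2
-\int_1^2\Tr\varphi(e^{-s\Delta})\f{ds}s ,
\end{equation}
which is a bounded function on $\M$. We have $U=0$ where
$\nu_1\ge\nu_*$, and in general $U\le C\sum_N\log_+(4\nu_*/\nu_N)$. Let
$r\ge0$. By Proposition \ref{prop:small}, outside a set of measure
$Ce^{-cr}$ the $N$th logarithm is at most $r/(n\sqrt N)$ for all
$N<n^2$. Their sum is then at most $2r$. Hence
\begin{equation}\label{eq:U}
\mu(U>r)\le Ce^{-cr}\qquad(r\ge0).
\end{equation}

We extend the heat operator from $R$ to $G^{2h}$. Let $p_s$ be the heat
kernel of $\HH$, and $\kappa_{s,\gamma}$ the operator on $L^2(\F)$ with
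kernel $p_s(y,\gamma y')$. Represent each $\gamma$ by a shortest word
$\hat\gamma$, compatibly with inversion, and put
$$K_s(x)=\sum_{\gamma\in\Gamma}\kappa_{s,\gamma}\otimes\Ad\hat\gamma(x),
\qquad x\in G^{2h},\ \ 1\le s\le2 .$$
This is a self-adjoint operator on $L^2(\F)\otimes\mathfrak{su}(n)$,
equal to $e^{-s\Delta}$ for $x\in R$. It is a contraction, since its
kernel is dominated by the heat kernel of $\Sig$. The trace norms
$|\kappa_{s,\gamma}|_1$ decay faster than exponentially in $|\gamma|$.

Along a unit speed geodesic in $G^{2h}$, a word $w$ of length $L$
satisfies $|\dot w|\le L$ and $|\ddot w|_1\le L^2$. Since $\Ad w$ is a
summand of $w\otimes\bar w$, this gives
\begin{equation}\label{eq:K}
|\dot K_s|_\infty\le C,\quad |\dot K_s|^2\le Cn,\quad
|\dot K_s|_1\le Cn^{3/2},\quad |\ddot K_s|_1\le Cn .
\end{equation}
For $\phi\in C^2[-1,1]$ with $\phi(0)=0$, the second derivative of
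$\Tr\phi(K_s)$ is bounded by
$\sup|\phi'|\,|\ddot K_s|_1+\sup|\phi''|\,|\dot K_s|^2$. Thus
\begin{equation}\label{eq:hess}
|\on{Hess}\Tr\phi(K_s)|_\infty\le Cn\|\phi\|_{C^2}.
\end{equation}

\subsection{Taylor's formula}
We view invariant functions on $G^{2h}$ as functions of flat
connections.

\begin{lemma}\label{lem:taylor}
Let $f$ be a real invariant $C^2$-function on $G^{2h}$, and $B$ a flat
connection with holonomy $\rho$ and $\nu_1\ge\nu_*$. Suppose that
$|\nabla f(\rho)|\le H$, and that $|\on{Hess}f|_\infty\le H$ everywhere.
Then there is a $B$-harmonic form $\xi$, with $\|\xi\|\le CH$, such that
for all flat $A$,
\begin{equation}\label{eq:taylor}
|f(A)-f(B)-\la\xi,A-B\ra|\le CH\|A-B\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha=A-B$. For a loop system $\mathbf c$ as in \ref{sec:dist},
put $L=\int_{\mathbf c}|\alpha|$. The holonomies of $B+t\alpha$ along
$\mathbf c$ describe a path in $G^{2h}$, starting at a conjugate of
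$\rho$, with speed at most $L$ and acceleration at most $CL^2$. The
derivative of $f$ along this path at $t=0$ is the integral over
$\mathbf c$ of $\alpha$, paired with a section of norm at most $H$. It
differs from $f(A)-f(B)$ by at most $CHL^2$. This is Taylor's formula if
$L\le1$, and for $L\ge1$ both quantities are $O(HL^2)$. Averaging over
$\mathbf c$ and using \eqref{eq:average}, we obtain \eqref{eq:taylor}
with a form $\xi'$ such that $\sup|\xi'|\le CH$.

Taking for $A$ gauge transforms of $B$ shows that $\xi'$ is co-closed.
So $\xi'=\xi+*d_B\eta$ with $\xi$ harmonic. The bound on $\nu_1$ gives
$\|\eta\|\le CH$. In a local flat frame, $\eta$ is the sum of a harmonic
function and the integral of $\xi'$ against the gradient of a Green's
function. As this gradient is integrable, $\sup|\eta|\le CH$, with $C$
independent of $n$. Finally $d_B\alpha=-\alpha\wedge\alpha$, since $A$
and $B$ are flat. Integration by parts gives
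$|\la *d_B\eta,\alpha\ra|\le CH\|\alpha\|^2$.
\end{proof}

\subsection{Supporting paraboloids}
Given a finite set $Z\subset\Gamma\setminus\{1\}$ and $\delta>0$, define
subsets of $\M$ by
\begin{align*}
\Om&=\{|\tau_\gamma|\le\delta\mbox{ for }\gamma\in Z\},\\
\Om_1&=\{|\tau_\gamma|\le\delta/2\mbox{ for }\gamma\in Z,\ \
\nu_1\ge4\nu_*,\ \ Q\le n^{1/10}\},\\
\Om_0&=\{d(\cdot,\Om_1)<n^{-1/4}\}.
\end{align*}
For large $n$ we have $\Om_1\subset\Om_0\subset\Om$. Propositions
\ref{prop:ld} and \ref{prop:small} and Lemma \ref{lem:Q} show that
\begin{equation}\label{eq:sets}
\mu(\Om_1)\to1,\qquad \mu(\M\setminus\Om)\le Ce^{-cn^2}.
\end{equation}
By \eqref{eq:K}, the function $e^{-\nu_1}=|K_1|_\infty$ is
$C$-Lipschitz. Together with Lemma \ref{lem:Q} this gives
\begin{equation}\label{eq:Om0}
\nu_1\ge2\nu_*,\qquad\sqrt Q\le n^{1/4+o(1)}\qquad\mbox{on }\Om_0 .
\end{equation}

\begin{proposition}\label{prop:support}
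One can choose $Z$ and $\delta$, independent of $n$, with the following
property. For each flat connection $B$ over $\Om_0$ there is a
$B$-harmonic form $\xi$, with $\|\xi\|\le Cn$, such that for all flat
connections $A$ over $\Om$,
$$ F(A)\ge F(B)+\la\xi,A-B\ra-\f n7\,\|A-B\|^2 .$$
\end{proposition}

\begin{proof}
Let $\eps>0$ be small. Choose a polynomial $P=\sum_{m\ge1}P_mu^m$ with
$\|\varphi-P\|_{C^2}\le\eps$, and put
$$w(\gamma)=w_1(\gamma)+\int_1^2\sum_mP_m\,g_{ms}(\gamma)\f{ds}s .$$
Since
$g_t=\f{\ell/k}{4\pi\sinh(\ell/2)}\int_\R e^{-t(1/4+r^2)}e^{ir\ell}dr$,
and $|\varphi_0(u)-P(u)|\le\eps u$ on $[0,e^{-1/4}]$, we have
$k\ell|w-w_\infty|\le C\eps$. By \eqref{eq:w} we may assume
\begin{equation}\label{eq:sixth}
k\ell\,|w(\gamma)|\le1/6 .
\end{equation}
Choose a finite set $S$ of classes with
$\sum_{[\gamma]\notin S}|w(\gamma)|\,|\gamma|^2\le\eps$. For fixed $B$,
Equation \eqref{eq:F} and the trace formula give
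\begin{equation}\label{eq:split}
F(A)=\on{const}-f(A)-\sum_{[\gamma]\in S}w(\gamma)\,
|\tr_\gamma(A)-\tr_\gamma(B)|^2,
\end{equation}
where $f$ is the following function on $G^{2h}$:
$$ f=\int_1^2\Tr(\varphi-P)(K_s)\f{ds}s
+\sum_{[\gamma]\notin S}w(\gamma)|\tr\hat\gamma|^2
+2\on{Re}\sum_{[\gamma]\in S}w(\gamma)\,\overline{\tr_\gamma(B)}\,\tr\hat\gamma .$$
We estimate the two non-constant terms of \eqref{eq:split} separately.

1) By \eqref{eq:hess}, the first term of $f$ has Hessian at most
$C\eps n$, with $C$ independent of $\eps$. So does the second, by the
choice of $S$. The Hessian of the third is $O(\sqrt{Q})=o(n)$, where
$Q=Q(B)$.

We claim that at the holonomy $\rho$ of $B$,
$|\nabla f|\le n^{3/4+o(1)}$. For the last two terms this follows from
\eqref{eq:Om0} and Cauchy-Schwarz, since $|w|=O(w_T)$. In the first term
we may replace $\varphi$ by $\varphi_0$ near $\rho$. The power series
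$\varphi_0-P$ has bounded coefficients, so it suffices to estimate the
gradients of
$$\Tr K_s^m=\sum_{\gamma_1,\ldots,\gamma_m}
\Tr(\kappa_{s,\gamma_1}\cdots\kappa_{s,\gamma_m})
\big(|\tr\hat\gamma_1\cdots\hat\gamma_m|^2-1\big).$$
Let $\gamma=\gamma_1\cdots\gamma_m$. If $\gamma=1$, the last factor has
a maximum at $\rho$, and its gradient vanishes. Otherwise its gradient
is at most $2\sqrt n\,|\tr_\gamma|\sum|\gamma_i|$. The coefficients
$\Tr(\kappa_{s,\gamma_1}\cdots\kappa_{s,\gamma_m})$ are non-negative.
Those belonging to a class $[\gamma]$ add up to $g_{ms}(\gamma)$, and
their total sum with weights $(\sum|\gamma_i|)^2$ is at most $Cm^2$. By
Cauchy-Schwarz,
$$\int_1^2|\nabla\Tr K_s^m|\,\f{ds}s\le Cm\sqrt{nQ}\qquad(m\le T/2).$$
For $m>T/2$, Equation \eqref{eq:K} gives the bound
$Cmn^{3/2}e^{-(m-1)\nu_*}$. Summing over $m$ proves the claim.

Lemma \ref{lem:taylor} now applies with $H=C\eps n$. We fix $\eps$ so
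small that the error in \eqref{eq:taylor} is at most
$\f n{56}\|\alpha\|^2$, where $\alpha=A-B$.

2) Since $\f1{56}+\f18=\f17$, it remains to arrange that
\begin{equation}\label{eq:quadratic}
\sum_{[\gamma]\in S}|w(\gamma)|\,|\tr_\gamma(A)-\tr_\gamma(B)|^2
\le\f n8\|\alpha\|^2 .
\end{equation}
In this step constants may depend on $S$. For $\gamma\ne1$, identify
$\HH$ conformally with the strip $\{x+iy:\,0<y<\pi\}$, so that $\gamma$
acts by $x\mapsto x+\ell$. The set
$N_\gamma=\{\pi/4\le y\le3\pi/4\}$ is a neighborhood of the axis of
bounded radius. Let $S'$ be the finite set of $\gamma\in\Gamma$ with
$[\gamma]\in S$ and $N_\gamma\cap\F\neq\emptyset$. Let $Z$ consist of
$S'$ and all $\gamma^{-1}\gamma'$ with $\gamma\ne\gamma'$ in $S'$.

If $\|\alpha\|^2\ge\delta n$, the left side of \eqref{eq:quadratic} is
at most $C\delta^2n^2\le C\delta n\|\alpha\|^2$, because both $A$ and
$B$ lie over $\Om$. This suffices if $\delta$ is small.

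Suppose $\|\alpha\|^2\le\delta n$. Lift $\alpha$ to $\HH$, using a
$B$-flat frame. Expand the trace of the holonomy of $B+t\alpha$ along
the closed curves $y=\on{const}$ in $N_\gamma$, and average over $y$.
This gives $\tr_\gamma(A)-\tr_\gamma(B)=l_\gamma+O(\|\alpha\|^2)$, with
$$ l_\gamma=\pm\f{2k}\pi\int_{\pi/4}^{3\pi/4}\!\int_0^{\ell/k}
\tr\big(\alpha(\partial_x)\rho(\gamma)\big)\,dx\,dy .$$
By Cauchy-Schwarz, $|l_\gamma|^2$ is at most $2k\ell/\pi$ times the
squared $L^2$-norm of the 1-form $\tr(\alpha\rho(\gamma))$ on this
rectangle. The rectangle is a fundamental domain for the centralizer of
$\gamma$ in $N_\gamma$. Cutting it along translates of $\F$ and using
\eqref{eq:sixth}, we get
$$\sum_{[\gamma]\in S}|w(\gamma)|\,|l_\gamma|^2\le
\f1{3\pi}\int_\F\sum_{\gamma\in S'}|\tr(\alpha\rho(\gamma))|^2
\le\f{(1+C\delta)\,n}{3\pi}\|\alpha\|^2 .$$
The last step is Bessel's inequality: by the choice of $Z$, the Gram
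matrix of the $\rho(\gamma)$, $\gamma\in S'$, has norm at most
$(1+C\delta)n$. The remainders $O(\|\alpha\|^2)$ are
$O(\sqrt{\delta n}\,\|\alpha\|)$. Since $3\pi>8$, we obtain
\eqref{eq:quadratic} for small $\delta$.
\end{proof}

\section{Measures of positive curvature}
We now replace $F$ by a plurisubharmonic minorant, and deduce the main
Theorems. A function $\psi$ on $\M$ is called $\theta\om$-psh if
$\psi+\theta\phi$ is plurisubharmonic whenever $\ddb\phi=\om$ locally.

\subsection{The Poincar\'e inequality}
The next Lemma is a form of the weighted Poincar\'e inequality for Fano
manifolds (Futaki \cite{Fu}). The proof by $L^2$-estimates does not
require compactness.

\begin{lemma}\label{lem:poincare}
Let $\psi$ be bounded and $\theta\om$-psh, with $\theta\le0.155\,n$. Let
$\sigma$ be the probability measure proportional to $e^{-\psi}D\mu$. Then
$$\on{Var}_\sigma(f)\le\f Cn\int|\nabla f|^2d\sigma$$
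for all bounded Lipschitz functions $f$ on $(\M,d_\M)$. If $E,E'$ are at
distance at least $r$, for $d$ or for $d_\M$, then
\begin{equation}\label{eq:two}
\sigma(E)\,\sigma(E')\le Ce^{-c\sqrt n\,r}.
\end{equation}
\end{lemma}

\begin{proof}
View $\sigma$ as a singular Hermitian metric on the anticanonical
bundle. By \eqref{eq:quillen} its curvature is at least
$(\f n{2\pi}-\theta)\om\ge cn\om$. Let $\M'\subset\M$ be a non-empty
affine open subset. The theorem of H\"ormander and Demailly
\cite[Corollary 5.3]{De} applies to any K\"ahler metric on a Stein
manifold, and to singular weights with such a curvature bound. It gives
a function $u$ on $\M'$ with $\bar\partial u=\bar\partial f$ and
$\int|u|^2d\sigma\le\f Cn\int|\bar\partial f|^2d\sigma$. The holomorphic
function $f-u$ is locally square integrable on $\M$. It therefore
extends to $\M$, and is constant. This proves the first claim. The
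second is the exponential concentration implied by a Poincar\'e
inequality \cite{GM}, \cite[Section 3.1]{Le}, together with
\eqref{eq:dist}.
\end{proof}

\subsection{The minimum principle}
We adapt the minimum principle of Kiselman \cite{Ki} and Loeb \cite{Lo}
to the gauge group.

\begin{lemma}\label{lem:min}
Let $\emptyset\ne Y_0\subset Y\subset\M$, let $\theta>0$, and let $H$ be
a bounded function on $Y$. Suppose that for each flat $B$ over $Y_0$
there is a $B$-harmonic form $\xi$, of norm bounded independently of
$B$, such that
\begin{equation}\label{eq:parab}
H(A)\ge H(B)+\la\xi,A-B\ra-\theta\|A-B\|^2
\end{equation}
for all flat $A$ over $Y$. Then there is a bounded $\theta\om$-psh
function $\psi$ on $\M$ with $\psi\le H$ on $Y$ and $\psi=H$ on $Y_0$.
\end{lemma}

\begin{proof}
For an arbitrary connection $A$, let $f(A)$ be the supremum of the right
side of \eqref{eq:parab} over all pairs $(B,\xi)$ with the stated
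properties. This function is gauge invariant and bounded above. Since
$f+\theta\|A\|^2$ is a supremum of affine functions, it is convex and
continuous. Put $\Psi=f+\theta\D$. If $\phi$ is a local potential for
$\om$, then \eqref{eq:donaldson} shows that $\Psi+\theta\pi^*\phi$ is
plurisubharmonic on holomorphic families. Define
$$\psi(x)=\inf\{\Psi(A):\ \pi(A)=x\}.$$
Taking $A$ flat gives $\psi\le H$ on $Y$.

Let $B$ lie over $Y_0$, and let $s$ be a traceless Hermitian function on
$\Sig$. The function $z\mapsto\Psi(e^{zs}\cdot B)$ is subharmonic on
$\C$ and depends only on $t=\on{Re}z$, so it is convex in $t$. At $t=0$
it equals $H(B)$. It is at least $H(B)-O(t^2)$, because $\D\ge0$ and
harmonic forms are orthogonal to the complex gauge orbit. Hence $t=0$ is
a minimum. By polar decomposition, $\psi=H$ on $Y_0$.

There is a local section of $\pi$ through each stable connection, so
$\psi$ is upper semicontinuous. Consider a small holomorphic disk
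$x(z)$, $|z|\le1$, with holomorphic lift $A(z)$. Let $v$ be a continuous
function on the circle with $v>(\psi+\theta\phi)\circ x$. The circle is
a finite union of arcs, on each of which some fixed $s$ satisfies
$(\Psi+\theta\pi^*\phi)(e^s\cdot A(z))<v(z)$. Interpolate linearly
between these $s$ on very short intervals. Given $\eps>0$, this yields a
smooth family $s(z)$ such that the mean of
$(\Psi+\theta\pi^*\phi)(e^{s(z)}\cdot A(z))$ over the circle is less
than the mean of $v+\eps$.

By \cite[Theorem 8.1.1]{PS}, a smooth loop in $\on{SL}(n,\C)$ is uniquely
the product of a based loop in $\SU(n)$ and a loop extending
holomorphically over the disk, and the factors depend smoothly on the
loop. Apply this at each point of $\Sig$ to write $e^{s(z)}=u(z)g(z)$.
Then $g(z)\cdot A(z)$ is a holomorphic lift of $x(z)$, gauge equivalent
to $e^{s(z)}\cdot A(z)$ on the circle. The mean value inequality for this
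lift bounds $(\psi+\theta\phi)(x(0))$ by the mean of $v+\eps$. So $\psi$
is $\theta\om$-psh. Finally, replace $\psi$ by $\max(\psi,\inf H)$.
\end{proof}

\subsection{The modified Liouville measure}
Apply Lemma \ref{lem:min} to Proposition \ref{prop:support}. We obtain a
bounded $\f n7\om$-psh function $\psi$ with $\psi\le F$ on $\Om$ and
$\psi=F=\log D$ on $\Om_0$. The measure $\mu'=e^{-\psi}D\mu$ satisfies
\begin{equation}\label{eq:compare}
\mu'=\mu\ \mbox{ on }\Om_0,\qquad \mu'\ge e^{-U}\mu\ \mbox{ on }\Om .
\end{equation}
We must exclude the possibility that most of its mass lies elsewhere.

\begin{proposition}\label{prop:mass}
For large $n$, $\mu'(\M)\le2$.
\end{proposition}

\begin{proof}
Let $\sigma_s=e^{-s\psi}D\mu$ for $0\le s\le1$, and $q=n^{1/10}$. On
$\Om_0$ we have $\sigma_s=D^{1-s}\mu$. By Lemma \ref{lem:Q} and
\eqref{eq:sets},
$$\sigma_0(\M)\le e^q,\qquad\sigma_s(\Om_0)\le e^q,\qquad
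\sigma_s(\Om_1)\ge e^{-q-2}.$$
Suppose $\sigma_s(\M)\le3e^q$. Then $\Om_1$ carries a fraction at least
$ce^{-2q}$ of the total mass. Its distance from $\M\setminus\Om_0$ is at
least $n^{-1/4}$. By \eqref{eq:two}, the latter set carries a fraction
at most $C\exp(2q-cn^{1/4})<\f12$. Hence
$$\sigma_s(\M)\le2\sigma_s(\Om_0)\le2e^q .$$
Since $\sigma_s(\M)$ is continuous in $s$, these inequalities hold for
all $s$. At $s=1$ the first one gives $\mu'(\M)\le2\mu(\Om_0)$.
\end{proof}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:riem}}
\label{sec:proofs}
Bounded values of $n$ are absorbed in the constant $C$. Let
$E\subset\M$ satisfy $\mu(E)\ge\f12$. Then
$\mu'(E)\ge\mu(E\cap\Om_0)\ge\f14$. For any Borel set $E'$ and any
$r\ge0$, Equations \eqref{eq:U}, \eqref{eq:sets} and \eqref{eq:compare}
give
\begin{equation}\label{eq:transfer}
\mu(E')\le Ce^{-cn^2}+Ce^{-cr}+e^r\mu'(E').
\end{equation}

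\begin{proof}[Proof of Theorem \ref{th:riem}]
By \eqref{eq:two} and Proposition \ref{prop:mass}, we have
$\mu'(d_\M(\cdot,E)\ge t)\le Ce^{-c\sqrt n\,t}$. Apply
\eqref{eq:transfer} with $r$ a small multiple of $\sqrt n\,t$. This
proves the Theorem for the metric chosen in Section \ref{sec:det}. The
$L^2$-norms for two metrics on $\Sig$ are comparable, uniformly in $n$.
The same is true for the quotient norms on cohomology, hence for the
distances $d_\M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $E^+=\{d(\cdot,E)\le K/\sqrt n\}$, where $K$ is a large constant. By
\eqref{eq:dist}, the function $H=-cn\,d(\cdot,E^+)^2$ satisfies the
hypothesis of Lemma \ref{lem:min} for small $c$, with $Y_0=E^+$,
$Y=\M$, $\xi=0$ and $\theta=n/100$. Let $\psi'$ be the resulting
function, and $\sigma_s=e^{-s\psi'}\mu'$ for $0\le s\le1$. Since
$\f17+\f1{100}<0.155$, Lemma \ref{lem:poincare} applies to the
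normalizations of these measures. They all agree with $\mu'$ on $E^+$.

Suppose $\sigma_s(\M)\le4$. Then $E$ carries a fraction at least
$\f1{16}$ of the mass. If $K$ is large, \eqref{eq:two} shows that the
complement of $E^+$ carries a fraction at most $\f13$. Hence
$\sigma_s(\M)\le\f32\mu'(E^+)\le3$. Since $\sigma_0(\M)\le2$, continuity
gives $\sigma_1(\M)\le3$. As $\psi'\le H$, this implies
$$\int\exp\big(cn\,d(\cdot,E^+)^2\big)\,d\mu'\le3 .$$
Therefore $\mu'(d(\cdot,E)\ge t)\le Ce^{-cnt^2}$. Apply
\eqref{eq:transfer} with $r$ a small multiple of $nt^2$. Since the
diameter of $(\M,d)$ is $O(\sqrt n)$, we get
$$\mu\big(d(\cdot,E)\ge t\big)\le Ce^{-cnt^2}\qquad(t\ge0).$$
This proves the Theorem for invariant functions, first with a median in
place of the mean, and then by integration with the mean.

For general $f$, the average $\bar f(\rho)=\int_Gf(u\rho u^{-1})\,du$ is
invariant and 1-Lipschitz. For fixed $\rho$, the function
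$u\mapsto f(u\rho u^{-1})$ is $C$-Lipschitz on $G$. Concentration on $G$
gives $\mu(|f-\bar f|\ge t)\le2e^{-cnt^2}$, and the Theorem follows.
\end{proof}

\appendix
\section{Small eigenvalues}
Here we prove Proposition \ref{prop:small}. Given $a,b\in G$, put
$\E(\phi)=|a\phi-\phi a|^2+|b\phi-\phi b|^2$ for Hermitian matrices
$\phi$. In an eigenbasis of $\phi$, with eigenvalues $\phi_i$,
$$\E(f(\phi))=\sum_{i,j}\big(|a_{ij}|^2+|b_{ij}|^2\big)
\big(f(\phi_i)-f(\phi_j)\big)^2 .$$
Thus 1-Lipschitz functions $f$ do not increase $\E$. For $\psi\ge0$, let
$P_t$ be the spectral projection of $\psi^2$ for $(t,\infty)$. The same
formula and Cauchy-Schwarz give the Cheeger type inequality of Connes
\cite{Co}:
\begin{equation}\label{eq:cheeger}
\int_0^\infty P_t\,dt=\psi^2,\qquad
\int_0^\infty\E(P_t)\,dt\le3|\psi|\sqrt{\E(\psi)} .
\end{equation}

\begin{lemma}\label{lem:proj}
Let $0<\eps\le1$, and let $W$ be an $N$-dimensional real space of
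traceless Hermitian matrices on which $\E(\phi)\le\eps^2|\phi|^2$. Then
there is an orthogonal projection $P$ with $c\sqrt N\le\rk P\le n/2$ and
$\E(P)\le C\sqrt\eps\,\rk P$.
\end{lemma}

\begin{proof}
We first show that for each projection $S$ of rank less than
$\sqrt N/4$ there is a projection $P\ne0$ with
\begin{equation}\label{eq:step}
\rk P\le n/2,\qquad \tr((1-S)P)\ge\tfrac18\rk P,\qquad
\E(P)\le96\,\eps\rk P .
\end{equation}
Choose $0\ne\phi\in W$ with $S\phi S=0$. Let $m$ be a median of its
eigenvalues, and $\psi=\phi-m$. Then $|\psi|^2=|\phi|^2+nm^2$, so
$|S\psi S|^2\le\f12|\psi|^2$. It follows that
$\tr((1-S)\psi^2)\ge\f14|\psi|^2$. Apply \eqref{eq:cheeger} to the
positive and negative parts of $\psi$, which have rank at most $n/2$.
The integral of
$$\tr((1-S)P_t)-\tfrac18\rk P_t-\tfrac1{96\eps}\E(P_t)$$
over both families is at least $(\f14-\f18-\f1{16})|\psi|^2>0$. So some
$P_t$ satisfies \eqref{eq:step}.

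Starting from $S_0=0$, let $P_i$ be the projection obtained from
$S_{i-1}$, and $S_i$ the projection onto the sum of the ranges of
$P_1,\ldots,P_i$. Stop as soon as $K=\sum\rk P_i\ge\sqrt N/4$. If the
last projection has rank at least $\sqrt N/4$ we are done. Otherwise
$K\le\sqrt N/2\le n/2$. Let $X_i=P_1+\cdots+P_i$, and let $X$ be the full
sum. Since $(1+X_{i-1})^{-1}\ge1-S_{i-1}$, and $1+x\ge2^x$ on $[0,1]$,
$$\f{\det(1+X_i)}{\det(1+X_{i-1})}\ge
\det\big(1+P_i(1-S_{i-1})P_i\big)\ge2^{\rk P_i/8}.$$
Hence $\tr\log(1+X)\ge K/12$. Now $X$ has trace $K$ and rank at most
$K$. Its eigenvalues up to $1/24$ contribute at most $K/24$. If $k$
eigenvalues are larger, they contribute at most $\sqrt{kK}$, because
$\log(1+x)\le\sqrt x$. Thus $k\ge K/576$.

Let $V$ be the block row $(P_1,P_2,\ldots)$. The absolute value of
$\left(\begin{smallmatrix}0&V\\V^*&0\end{smallmatrix}\right)$ has
$X^{1/2}$ as its first diagonal block. Letting $a,b$ act diagonally, the
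Lipschitz property gives $\E(X^{1/2})\le2\sum\E(P_i)\le C\eps K$. By
\eqref{eq:cheeger} with $\psi=X^{1/2}$, some $t\in(0,1/24)$ has
$\E(P_t)\le C\sqrt\eps\,K$. The rank of this projection lies between
$K/576$ and $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Let $a=\rho(a_1)$, $b=\rho(b_1)$. View a section $\phi$ of the adjoint
bundle as an equivariant function on $\HH$, and let $\bar\phi$ be its
mean over $\F$. Its means over $a_1\F$ and $b_1\F$ are
$a\bar\phi a^{-1}$ and $b\bar\phi b^{-1}$. Apply the scalar Poincar\'e
inequality to the entries of $\phi$, on a disk containing these three
domains. If $\|d\phi\|^2\le\nu\|\phi\|^2$ with $\nu$ small, it gives
$|\bar\phi|\ge c\|\phi\|$ and $\E(i\bar\phi)\le C\nu|\bar\phi|^2$. So
$\nu_N\le\nu$ implies $N<n^2$. By Lemma \ref{lem:proj}, it also implies
that there is a projection $P$ of some rank $k\in[c\sqrt N,n/2]$ with
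$\E(P)\le\eta^2k$, where $\eta=C\nu^{1/8}$.

Let $p_k$ be the Haar measure of the set of $(a,b)$ admitting such a
projection of rank $k$. Let $\beta(\eta)$ be the invariant probability
of a Hilbert-Schmidt ball of radius $\eta\sqrt k$ in the Grassmannian of
rank $k$ projections. For small $\eta$, Szarek's estimate
\cite[Theorem 5.11]{AS} states that
$$(c\eta)^{2k(n-k)}\le\beta(\eta)\le(C\eta)^{2k(n-k)} .$$
If $P$ exists, every point in the ball around $P$ is moved by at most
$3\eta\sqrt k$ by both $a$ and $b$. Since $a,b$ are independent, Fubini's
theorem gives $p_k\,\beta(\eta)\le\beta(3\eta)^2$. Therefore
$p_k\le(C\eta)^{kn}$ for small $\eta$. Sum over $k\ge c\sqrt N$, choose
$\nu_*$ small, and apply Lemma \ref{lem:half}.
\end{proof}

\end{document}
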